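\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Divergence of the perturbation series of polynomial anharmonic oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a polynomial on $\R^n$ of degree greater than two with a
non-degenerate minimum. Assuming that its radial derivative and its
leading form are positive, we show that the semi-classical expansion of
every eigenvalue of $-h^2\Delta+V$ has radius of convergence zero. In one
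variable we prove factorial divergence for every polynomial of degree
greater than two, at every non-degenerate critical point.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this note is the perturbation theory of the operator
\begin{equation}\label{P}
P(h)=-h^2\Delta+V(x),\qquad V=V_2+V_3+\cdots+V_d,\quad d>2,
\end{equation}
on $\R^n$, where $V_j$ is a real homogeneous polynomial of degree $j$.
Except in \S 4 we assume that
\begin{equation}\label{hyp}
V_2(x)>0,\quad V_d(x)>0,\quad x\cdot\nabla V(x)>0\qquad\text{for } x\neq0.
\end{equation}
In particular $d$ is even. The third condition follows from the first if
$V$ is convex. We choose coordinates in which $V_2=\sum\nu_i^2x_i^2$, with
$\nu_i>0$. The substitution $h=g^2$, $x=g\zeta$ turns $h^{-1}P(h)$ into
\begin{equation}\label{H}
H(g)=H_0+\sum_{j=1}^{d-2}g^jQ_j(\zeta),\qquad H_0=-\Delta+V_2,\quad Q_j=V_{j+2}.
\end{equation}
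Let $\calP$ be the space of polynomial multiples of
$\exp(-\frac12\sum\nu_i\zeta_i^2)$. By a \emph{Rayleigh--Schr\"odinger
series} we mean a formal series $E(g)=\sum E_kg^k$ for which
$(H(g)-E(g))u=0$ has a formal solution $u=\sum g^ku_k$ with $u_k\in\calP$
and $u_0\ne0$. For each $j$ the $j$-th eigenvalue of $P(h)$ is asymptotic,
as $h\to0$, to $hE(\sqrt h)$ for such a series (see \cite{HSj,Si2}).

Ever since Dyson's argument \cite{Dy} in quantum electrodynamics, these
series have been expected to diverge. Could there nevertheless be an
anharmonic oscillator, and a level, for which the series converges? We
will show that there is none.

\begin{theorem}\label{One}
If $V$ satisfies (\ref{hyp}), every Rayleigh--Schr\"odinger series of
(\ref{P}) has radius of convergence zero.
\end{theorem}

The level may be degenerate, and no sign condition is placed on the
individual terms $V_3,\dots,V_{d-1}$. If the $\nu_i$ are rationally
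independent, the series $hE(\sqrt h)$ are obtained by evaluating the
quantum Birkhoff normal form of $P$ at quantized values of the actions
\cite{Sj}. So this normal form diverges as well, even when the classical
one converges.

The earlier proofs of divergence known to us use positivity or a special
form of the potential. Jaffe \cite{Ja}, for two-dimensional field
theories, and Bender and Wu \cite{BW}, for the ground state of $x^2+x^4$,
use the fact that all contributions of a given order have the same sign.
Simon \cite{Si1} treats the quartic oscillator by means of Symanzik's
scaling and the Herglotz property of the eigenvalues. Harrell and Simon
\cite{HaS} obtain the large-order asymptotics from a dispersion relation,
and odd monomials are studied in \cite{CGM}. There is a corresponding
theory in several variables for families $H_0+\beta U$ which are
\emph{linear} in the coupling constant (see the survey \cite{Rev}). But
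(\ref{H}) is such a family only when $V=V_2+V_d$. For a general polynomial
the contributions of a given order have both signs, and one has to rule out
cancellation among them.

Such cancellation does occur for operators very close to (\ref{P}), namely
\begin{equation}\label{PW}
P(h)=-h^2\Delta+V+hW,\qquad W=W_1+\cdots+W_{d/2-1},
\end{equation}
with $W_j$ homogeneous of degree $j$. (In (\ref{H}) one then has
$Q_j=V_{j+2}+W_j$.) Herbst and Simon \cite{HeS} found examples with a
convergent series, and quasi-exactly solvable models \cite{Tu} provide
many more. The question of when the series converges is raised in
\cite{KSTU} and studied there for two families of models. We will deduce
Theorem \ref{One} from the following result on (\ref{PW}).

\begin{theorem}\label{Two}
Let $V$ satisfy (\ref{hyp}). Then only finitely many
Rayleigh--Schr\"odinger series of (\ref{PW}) converge, and the sum of each
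of them is an algebraic function of $g$. If one of them converges, there
is a $\lambda\in\C$ such that $\lambda$ and $e^{-8\pi i/(d+2)}\lambda$ are
both eigenvalues of $-\Delta+V_d+W_{d/2-1}$ on $L^2(\R^n)$.
\end{theorem}

The eigenvalues of $-\Delta+V_d$ are strictly positive, and
$e^{-8\pi i/(d+2)}\neq1$ for $d>2$. Hence Theorem \ref{Two} implies
Theorem \ref{One}, and gives the same conclusion whenever $\deg W<d/2-1$.

The proof never estimates a coefficient from below. We show in \S 2 that
the sum of a convergent series is a true eigenvalue. In \S 3 we let $h$
turn once around the origin, as Dyson did. We find that the eigenvalue is
shared by a second, rotated problem, and we follow the common eigenvalue to
$h=\infty$. We also show there that the last condition in (\ref{hyp})
cannot be omitted when $n=2$. In \S 4 we show that when $n=1$ no positivity
or reality assumption is needed, and that the divergence is factorial.

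\section{Formal eigenvalues and true eigenvalues}

The method of this section is that of the Borel summability theorem of
Graffi, Grecchi and Simon \cite{GGS}. We combine it with complex dilation
\cite{AC} under a virial condition, as in \cite{BCD}. We will use the
following consequence of the Phragm\'en--Lindel\"of principle (Watson's
uniqueness theorem, see \cite{Ba}):
\begin{enumerate}
\item[(W)] A function which is holomorphic and $O(e^{-c/|h|})$, $c>0$, for
small $|h|$ in a sector of opening greater than $\pi$ is identically zero.
\end{enumerate}
The letters $c,C$ denote positive constants which may change from line to
line. In the first two lemmas $V_3,\dots,V_d$ and $W$ may have arbitrary
complex coefficients.

Let $\calG$ be the set of series $\sum c_kg^k$ with
$|c_k|\le C^{k+1}k^{k/2}$ for some $C$. It is a ring, it contains the
convergent series, and $gf\in\calG$ implies $f\in\calG$. Let
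$\calP_m\subset\calP$ be the span of the Hermite functions of degree at
most $m$.

\begin{lemma}\label{formal}
A Rayleigh--Schr\"odinger series $E\in\calG$ has a formal eigenfunction
with $u_0\ne0$, $u_k\in\calP_{m+3k}$ and
$\norm{u_k}_{L^2}\le C^{k+1}k^{k/2}$, for some $m$ and $C$.
\end{lemma}

\begin{proof}
Let $\calK=\ker(H_0-E_0)$, and choose $m$ with $\calK\subset\calP_m$. Let
$\Pi$ be the orthogonal projection on $\calK$, and let $R$ be zero on
$\calK$ and $(H_0-E_0)^{-1}$ on $\calK^\perp$. Let $U_0:\calK\to\calP$ be
the inclusion, put $Q_j=0$ for $j>d-2$, and for $k\ge1$ set
\[
U_k=-R\sum_{j=1}^k(Q_j-E_j)U_{k-j},\qquad
M_k=\Pi\sum_{j=1}^k(Q_j-E_j)U_{k-j}.
\]
The series $U=\sum g^kU_k$ and $M=\sum_{k\geq1} g^kM_k$ satisfy
$(H-E)U=M$ and $\Pi U=I$. Since $\deg Q_j\le j+2\le3j$, the map $U_k$ has
values in $\calP_{m+3k}$.

Writing $\zeta_i$ in terms of creation and annihilation operators, one sees
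that $R\zeta_i$ and $R\zeta_i\zeta_{i'}$ are bounded, and that
$\norm{\zeta_if}\le C\sqrt{l+1}\norm f$ on $\calP_l$. Hence for some $C_1$
\[
\norm{U_k}\le\sum_{j=1}^kC_1^jk^{j/2}\norm{U_{k-j}},
\]
and by induction $\norm{U_k}\le(2C_1)^kk^{k/2}$. Each $\Pi Q_j$ is bounded,
so the entries of the matrix $M$ lie in $\calG$.

Let $u$ be any formal eigenfunction. Then $u_0\in\calK$, so $\Pi u\neq0$.
The series $w=u-U\Pi u$ satisfies $\Pi w=0$ and $(I-\Pi)(H-E)w=0$, so it
has no first non-zero coefficient. Thus $w=0$, $M\Pi u=0$ and $\det M=0$.
Since $\calG$ is an integral domain, $M$ has a non-zero null vector $v$
with entries in $\calG$. After division by a power of $g$ we have
$v(0)\ne0$, and $Uv$ is the required eigenfunction.
\end{proof}

We now truncate. For $\delta>0$ and $g\in\C\setminus0$ put
\[
K=\lfloor\delta|g|^{-2}\rfloor,\qquad
\tilde E(g)=\sum_{k\le K}E_kg^k,\qquad \tilde u=\sum_{k\le K}g^ku_k,
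\]
and let
$\Gamma_\epsilon=\{\zeta\in\C^n:\re\sum\nu_i\zeta_i^2\ge\epsilon|\zeta|^2\}$.

\begin{lemma}\label{quasi}
Let $E$ and $u$ be as in Lemma \ref{formal}, let $\epsilon>0$, and let
$\delta$ be sufficiently small. Then as $g\to0$ we have
$\tilde E(g)\to E_0$ and, uniformly on $\Gamma_\epsilon$,
\begin{align*}
|\tilde u-u_0|+|\nabla(\tilde u-u_0)|&=o(1)\,e^{-c|\zeta|^2},\\
|(H(g)-\tilde E(g))\tilde u|&\le Ce^{-c/|g|^2}e^{-c|\zeta|^2}.
\end{align*}
If $E$ converges, then $E(g)-\tilde E(g)=O(e^{-c/|g|^2})$.
\end{lemma}

\begin{proof}
Apply Cauchy's inequality on $|t|=\sqrt l$ to the generating function
$e^{2\zeta t-t^2}$. It shows that the $l$-th normalized Hermite function of
one variable is bounded by $e^{l+2\sqrt l|\zeta|}|e^{-\zeta^2/2}|$.
Therefore
\[
|f(\zeta)|+|\nabla f(\zeta)|\le C^{l+1}\norm{f}e^{-\epsilon|\zeta|^2/4}
\qquad (f\in\calP_l,\ \zeta\in\Gamma_\epsilon).
\]
So $g^ku_k$ and its gradient are bounded by
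$C(C|g|\sqrt k)^ke^{-\epsilon|\zeta|^2/4}$, and $g^kE_k$ is bounded by
$C(C|g|\sqrt k)^k$. For small $\delta$ and $k\le K$ we have
$C|g|\sqrt k\le\frac12$. The two limits follow by dominated convergence.

In $(H(g)-\tilde E)\tilde u$ all terms of order at most $K$ in $g$ cancel.
There remain $O(K^2)$ terms, $g^{j+k}Q_ju_k$ and $g^{j+k}E_ju_k$ with
$j+k>K$. Each is bounded by
$C2^{-K}(1+|\zeta|)^de^{-\epsilon|\zeta|^2/4}$, which gives the second
estimate. The last assertion is the bound on the tail of a geometric
series.
\end{proof}

\begin{theorem}\label{true}
Assume (\ref{hyp}). If $E$ is a convergent Rayleigh--Schr\"odinger series
of (\ref{PW}), then $hE(\sqrt h)$ is an eigenvalue of $P(h)$ for all small
$h>0$.
\end{theorem}

\begin{proof}
By (\ref{hyp}), $V$ is comparable to $|x|^2+|x|^d$. The function
$\rho=x\cdot\nabla V/V$ is positive on $\R^n\setminus0$, and tends to $2$
at the origin and to $d$ at infinity. Moreover
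$V(e^{i\tau}x)=V(x)(1+i\tau\rho(x)+O(\tau^2))$ uniformly in $x$. So there
are $\tau_0>0$ and $0<b_1<2<b_2$ such that, for $x\ne0$ and
$0<|\tau|\le\tau_0$,
\begin{equation}\label{virial}
b_1\le\frac{\arg V(e^{i\tau}x)}{\tau}\le b_2,\qquad
\frac12\le\frac{|V(e^{i\tau}x)|}{V(x)}\le2.
\end{equation}
Fix $\eta>0$ with $\eta\pi/2\le\tau_0$ and $\eta b_2\le2$. Then fix
$\gamma_0\in(\pi/4,\pi/2)$ with $(2-\eta b_1)\gamma_0<\pi/2$. For small
$g=|g|e^{i\gamma}$ with $|\gamma|\le\gamma_0$, consider on $L^2(\R^n_s)$
\[
G(g)=-g^{2-2\eta}\Delta+g^{-2}V(g^\eta s)+W(g^\eta s).
\]
A real dilation makes $G(g)$ unitarily equivalent to
\[
G^\flat(g)=-e^{2i\sigma}\Delta+g^{-2}V(|g|e^{i\eta\gamma}s)+W(|g|e^{i\eta\gamma}s),
\qquad\sigma=(1-\eta)\gamma,
\]
which is $H(g)$ restricted to $\zeta=e^{-i\sigma}s$. Note that
$|\sigma|\le(1-\eta)\gamma_0<\pi/4$.

By (\ref{virial}), the arguments of $e^{2i\sigma}$ and of
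$g^{-2}V(|g|e^{i\eta\gamma}s)$ are at most $(2-\eta b_1)\gamma_0<\pi/2$ in
absolute value. The term $W$ is bounded by $CV(|g|s)^{1/2}$, hence by
$C|g|(1+|g|^{-2}V(|g|s))$. So $G(g)$ is defined by a closed sectorial form
on $\{v\in H^1:|s|^{d/2}v\in L^2\}$, and it is a holomorphic family of type
(B) in the sense of \cite[Ch.~VII]{Ka}. Furthermore
\begin{equation}\label{coercive}
\re\langle(G^\flat(g)+1)v,v\rangle\ge c\norm v_\calB^2,\qquad
\norm v_\calB^2=\norm{\nabla v}^2+\norm{|s|v}^2,
\end{equation}
and the space $\calB$ defined by this norm embeds compactly in $L^2$.

Let
\begin{equation}\label{A}
A_\sigma=-e^{2i\sigma}\Delta+e^{-2i\sigma}V_2,\qquad|\sigma|<\pi/4 .
\end{equation}
This is an analytic dilation of $H_0$, so it has the same eigenvalues as
$H_0$, with the same algebraic multiplicities. Suppose that $g_l\to0$,
$\sigma_l\to\sigma$, and $f_l\to f$ weakly in $L^2$. By (\ref{coercive}) the
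functions $v_l=(G^\flat(g_l)+1)^{-1}f_l$ are bounded in $\calB$. The
coefficients of $G^\flat(g_l)$ converge locally uniformly to those of
$A_\sigma$, so the only weak limit point of the $v_l$ is
$(A_\sigma+1)^{-1}f$. By compactness the convergence is strong in $L^2$. It
follows that $(G^\flat(g_l)+1)^{-1}\to(A_\sigma+1)^{-1}$ in norm.

Now take a small circle about $E_0$. For small $g$ in our sector the
resolvent of $G(g)$ is uniformly bounded on this circle, and the
corresponding Riesz projection, $\Pi(g)$, has rank $\dim\calK$. The function
\[
\chi(g)=\det\bigl((G(g)-E(g))|_{\operatorname{ran}\Pi(g)}\bigr)
\]
is holomorphic, and the operator whose determinant is taken is uniformly
bounded.

Apply Lemma \ref{quasi} to $\tilde u(e^{-i\sigma}s)$ and undo the dilation.
We get a Schwartz function $f$ with $\norm f\ge c$ and
$\norm{(G-E)f}\le Ce^{-c/|g|^2}$. Since
\[
\Pi(g)f-f=\frac1{2\pi i}\oint\frac{(z-G)^{-1}(G-E)f}{z-E}\,dz,
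\]
the vector $\Pi(g)f$ has the same two properties. So the smallest singular
value of $G-E$ on $\operatorname{ran}\Pi(g)$ is exponentially small, and
$\chi(g)=O(e^{-c/|g|^2})$. In the variable $h=g^2$ our sector has opening
$4\gamma_0>\pi$, so $\chi\equiv0$ by (W). For $g>0$ the operator $G(g)$ is
unitarily equivalent to $h^{-1}P(h)$, and the theorem follows.
\end{proof}

\section{The proof of Theorem \ref{Two}}

\subsection{The spectral curve}
From now on let
\[
N=d+2,\qquad\omega=e^{4\pi i/N}.
\]
We use Symanzik's scaling, as in \cite{Si1}, and we regard the eigenvalues
as the points of an analytic curve, as in \cite{EG}. For $h>0$ the
substitution $a=h^{-2/N}$, $y=ax$ turns $a^dP(h)$ into
\[
L(a)=-\Delta+V_d(y)+q_a(y),\qquad
q_a=\sum_{j=2}^{d-1}a^{d-j}V_j+\sum_{j=1}^{d/2-1}a^{d/2-1-j}W_j .
\]
This expression is a polynomial in $a$. For every $\epsilon>0$, Young's
inequality gives
\begin{equation}\label{young}
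|q_a(y)|\le\epsilon V_d(y)+C_\epsilon(1+|a|)^d\qquad(a\in\C,\ y\in\R^n).
\end{equation}
So $L(a)$ is an entire family of type (B) with compact resolvent. The set
\[
\Sigma=\{(a,\lambda)\in\C^2:\lambda\text{ is an eigenvalue of }L(a)\}
\]
is closed, and locally it is the zero set of the determinant of
$L(a)-\lambda$ on the range of a Riesz projection. Thus $\Sigma$ is an
analytic subset of $\C^2$, and so is
\[
Z=\{(a,\lambda)\in\Sigma:(\omega a,\omega^{-2}\lambda)\in\Sigma\}.
\]
We claim that
\begin{equation}\label{bound}
|\lambda|\le C(1+|a|)^d\qquad\text{on }Z.
\end{equation}
Indeed, pair each of the two eigenvalue equations with its normalized
eigenfunction and use (\ref{young}). This gives
$\lambda=t+r=\omega^2(t'+r')$ with $t,t'\ge0$ and
\[
|r|+|r'|\le\epsilon(t+t')+2C_\epsilon(1+|a|)^d .
\]
Since $N>4$ we have $\omega^2\ne1$, so $|t-\omega^2t'|\ge c(t+t')$ with $c$
depending only on $N$. Taking $\epsilon=c/2$ proves (\ref{bound}). (This is
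the step which fails for the harmonic oscillator.)

We combine (\ref{bound}) with a standard fact about analytic sets (see
\cite{Ch}).

\begin{lemma}\label{alg}
Let $Z$ be a closed analytic subset of $\C^2$ satisfying (\ref{bound}), and
suppose that the set $Z'$ of its non-isolated points is not empty. Then $Z'$
is the zero set of a polynomial $F(a,\lambda)$ which is monic and of
positive degree in $\lambda$. In particular $Z$ contains a point with $a=0$.
\end{lemma}

\begin{proof}
By (\ref{bound}), $Z'$ is an analytic set of pure dimension one whose
projection to the $a$-plane is proper. This projection is therefore a finite
branched covering of the whole plane. The elementary symmetric functions of
the points of a fiber are holomorphic outside a discrete set, and they are
polynomially bounded. By the theorems of Riemann and Liouville they are
polynomials. Up to sign, they are the coefficients of $F$.
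\end{proof}

\subsection{Turning $h$ around the origin}
Let $E$ be a convergent Rayleigh--Schr\"odinger series. Writing $a=e^\xi$
and $g=e^{-N\xi/4}$, we put
\begin{equation}\label{lambda}
\lambda_E(\xi)=a^dg^2E(g)=e^{(d/2-1)\xi}\,E(e^{-N\xi/4}).
\end{equation}
This function is holomorphic in a half-plane $\re\xi>T$. The set of $\xi$
with $(e^\xi,\lambda_E(\xi))\in\Sigma$ is an analytic subset of the
half-plane. By Theorem \ref{true} it contains all large real $\xi$, so it is
the whole half-plane.

The reflection $\zeta\mapsto-\zeta$ conjugates $H(g)$ to $H(-g)$. So
$\check E(g)=E(-g)$ is also a convergent Rayleigh--Schr\"odinger series, and
the same conclusion holds for it. By (\ref{lambda}),
\begin{equation}\label{turn}
\bigl(e^{\xi+4\pi i/N},\ \lambda_{\check E}(\xi+4\pi i/N)\bigr)
=\bigl(\omega e^\xi,\ \omega^{-2}\lambda_E(\xi)\bigr).
\end{equation}
The left side lies in $\Sigma$. Hence the curve
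$\xi\mapsto(e^\xi,\lambda_E(\xi))$ lies in $Z$, and therefore in $Z'$.

By Lemma \ref{alg} we have $F(e^\xi,\lambda_E(\xi))=0$, so $E$ is an
algebraic function of $g$. The polynomial $F$ does not depend on $E$, so
there are at most $\deg_\lambda F$ convergent series. Finally, $Z$ contains
a point $(0,\lambda)$. This says that $\lambda$ and $\omega^{-2}\lambda$ are
both eigenvalues of $L(0)=-\Delta+V_d+W_{d/2-1}$. \qed

\subsection{Two examples}
The convergent series allowed by Theorem \ref{Two} do occur. Take the sextic
model of \cite{Tu}: $n=1$, $V=x^2(1+x^2)^2$ and $W=-(4l+3)x^2$, with
$l\geq 0$ an integer. Then (\ref{hyp}) holds, and $P(h)$ preserves the space
of functions $p(x)\exp(-(x^2/2+x^4/4)/h)$ with $p$ an even polynomial of
degree at most $2l$. This gives $l+1$ algebraic eigenvalues. So the
condition $\deg W<d/2-1$ for divergence is sharp.

Next take $n=2$, $W=0$ and
\[
V=|\nabla f|^2,\qquad f=\tfrac12(x_1^2+x_2^2)+\tfrac13(x_1^3-3x_1x_2^2).
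\]
Here $V_2=|x|^2$ and $V_4=|x|^4$. Since $\Delta f=2$ we have
$P(h)e^{-f/h}=2he^{-f/h}$, and expanding $e^{-f(g\zeta)/g^2}$ in powers of
$g$ shows that $E\equiv2$ is a Rayleigh--Schr\"odinger series. So Theorem
\ref{One} is false without the last condition in (\ref{hyp}). In this
example $V$ has three more zeros. We do not know whether, for $n\ge2$, that
condition can be weakened to $V(x)>0$ for $x\neq0$.

\section{An extension to all polynomials in one variable}

Let $n=1$. After subtracting a constant, translating and rescaling, a
complex polynomial of degree $d\ge3$ with a non-degenerate critical point
takes the form
\[
V=x^2+c_3x^3+\cdots+c_dx^d,\qquad c_j\in\C,\quad c_d\ne0.
\]
We take $W=0$. For each $E_0\in\{1,3,5,\dots\}$ there is exactly one
Rayleigh--Schr\"odinger series with constant term $E_0$. By uniqueness it is
even in $g$, so that $E=\sum E_{2k}h^k$.

\begin{theorem}\label{Three}
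For every such $V$ and every $E_0$ the series $\sum E_{2k}h^k$ diverges. In
fact there are no constants $C$ and $\kappa<1$ such that
\begin{equation}\label{sub}
|E_{2k}|\le C^{k+1}(k!)^\kappa\qquad\text{for all }k.
\end{equation}
\end{theorem}

The bound (\ref{sub}) does hold with $\kappa=1$ (see \cite{Ga}), so the
Gevrey order is exactly one. The proof follows \S\S 2--3, with the real line
replaced by a curve of steepest descent. Multiplying $g$ by a constant, we
may assume that $c_d=1$.

With $a=h^{-2/N}$, $y=ax$ and $\lambda=a^dhz$, the equation
$P(h)\psi=hz\psi$ becomes
\begin{equation}\label{ode}
-v''+(y^d+q_a(y))v=\lambda v,\qquad
q_a=\sum_{j=2}^{d-1}c_ja^{d-j}y^j,\quad c_2=1.
\end{equation}
We recall the following from \cite{Sib}. For $j\in\Z/N$ let $S_j$ be the
sector $|\arg y-2\pi j/N|<\pi/N$. There is a solution $Y_j$ of (\ref{ode}),
entire in $(y,a,\lambda)$ and non-trivial for each $(a,\lambda)$, which
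decays exponentially together with its derivative in closed subsectors of
$S_j$. Any solution not proportional to $Y_j$ grows exponentially there.
The solutions $Y_j$ and $Y_{j+1}$ are always independent.

Let $\Sigma_{j,j'}\subset\C^2$ be the zero set of the Wronskian of $Y_j$
and $Y_{j'}$. If $v(y)$ solves (\ref{ode}) with parameters
$(\omega a,\omega^{-2}\lambda)$, then $v(\omega y)$ solves it with
parameters $(a,\lambda)$. Hence
\begin{equation}\label{rot}
(\omega a,\omega^{-2}\lambda)\in\Sigma_{j,j'}\iff(a,\lambda)\in\Sigma_{j-2,j'-2}.
\end{equation}
The next lemma replaces Theorem \ref{true}.

\begin{lemma}\label{sum}
If (\ref{sub}) holds with $0\le\kappa<1$, then $E$ converges. Moreover,
there are $j,j'$ with $j'-j\not\equiv0,\pm1\pmod N$ such that
$(e^\xi,\lambda_E(\xi))\in\Sigma_{j,j'}$ whenever $\re\xi$ is large.
\end{lemma}

\begin{proof}
\emph{The curves.} For $\theta\in\R$ define $x(t)=e^{i\theta/2}t+O(t^2)$ by
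\[
\int_0^{x(t)}\sqrt V\,dx=\tfrac12e^{i\theta}t^2,
\]
and continue $x(t)$ along the real axis. Its two halves are trajectories of
the quadratic differential $e^{-2i\theta}V\,dx^2$. A trajectory of a
polynomial quadratic differential either ends at a zero or tends to infinity
in a definite direction \cite{St}. The integrals of $\sqrt V$ from $0$ to
the zeros of $V$ take countably many values, so the first alternative occurs
for only countably many $\theta$. Call the other values of $\theta$
\emph{good}.

For good $\theta$ we have $e^{i\theta}t^2/2\sim\pm(2/N)x^{N/2}$ at both
ends. So $x(t)$ is defined for all real $t$, and its arguments at the two
ends tend to $(2\theta+2\pi j)/N$ and $(2\theta+2\pi j')/N$ for some
$j,j'\in\Z/N$. We have $x'=e^{i\theta}t/\sqrt{V(x)}\ne0$. Put
\[
m(t)=e^{-i\theta}x'(t)^2,\qquad p(t)=(x')^{1/2}\bigl((x')^{-1/2}\bigr)''.
\]
Then $m(0)=1$, and $m=O(|x|^{1-d/2})$ at infinity. Also $x'/x=O(1/t)$ and
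$x''/x'=1/t-V'x'/2V$, which gives $p=O(t^{-2})$. So $m$ and $p$ are bounded.

\medskip
\emph{The eigenvalue.} Let $\theta$ be good. Let $h=g^2$ tend to zero on
the Riemann surface of the logarithm, with $\sigma=(\arg h-\theta)/2$ in a
compact subset of $(-\pi/4,\pi/4)$. Put $t=|g|s$ and
$\psi(x(t))=x'(t)^{1/2}w(s)$. The Liouville transformation gives
\begin{equation}\label{liou}
e^{-i\theta}(x')^{3/2}\,(h^{-1}P(h)-z)\psi=D(z)w,\qquad D(z)=A_\sigma-z+T,
\end{equation}
where $A_\sigma$ is the operator (\ref{A}) and $T$ is multiplication by
\[
z\bigl(1-m(|g|s)\bigr)+he^{-i\theta}p(|g|s).
\]
The curve $y=ax(t)$ tends to infinity in closed subsectors of $S_j$ and
$S_{j'}$. So $D(z)$ has a kernel in $L^2(\R)$ exactly when
$(a,a^dhz)\in\Sigma_{j,j'}$.

Let $|z-E_0|\le1$. The function $T$ is bounded and tends to zero locally
uniformly in $s$, so $T\to0$ in norm as a map from $\calB$ to $L^2$. The
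eigenvalue $E_0$ of $A_\sigma$ is algebraically simple. On the complementary
spectral subspace, $(A_\sigma-z)^{-1}$ is uniformly bounded from $L^2$ to
$\calB$. Eliminating this subspace reduces $D(z)$ to a scalar Schur
complement $E_0-z+o(1)$, which is holomorphic in $z$. By Rouch\'e's theorem
$D(z)$ has a kernel at exactly one point $z_\theta(h)$ of the disc, and
\begin{equation}\label{res}
|z-z_\theta(h)|\,\norm w\le C\norm{D(z)w}.
\end{equation}
In particular $\Sigma_{j,j'}$ is neither empty nor all of $\C^2$, so
$j'-j\not\equiv0,\pm1$. Being the only zero in the disc of a holomorphic
Wronskian, $z_\theta(h)$ is holomorphic in $h$.

By (\ref{sub}) we have $E\in\calG$. Let $\beta(t)$ be a cut-off function,
equal to $1$ near $0$, with support so small that
$x(t)/g\in\Gamma_\epsilon$ on it for some $\epsilon>0$. Apply (\ref{res})
with $z=\tilde E(g)$ and $w=\beta(t)x'(t)^{-1/2}\tilde u(x(t)/g)$. Where
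$\beta'\neq0$ we have $|x(t)/g|\ge c/|g|$. So Lemma \ref{quasi} and
(\ref{liou}) give $\norm w\ge c$ and $\norm{D(z)w}\le Ce^{-c/|h|}$, whence
\begin{equation}\label{close}
|z_\theta(h)-\tilde E(g)|\le Ce^{-c/|h|}.
\end{equation}

\medskip
\emph{Convergence.} There are only finitely many pairs $(j,j')$. So every
interval contains good values $\theta_1<\theta_2<\theta_1+1$ with the same
pair. By uniqueness $z_{\theta_1}=z_{\theta_2}$ where both are defined.
Together they define a function $z(h)$ which satisfies (\ref{close}) on a
sector of opening greater than $\pi$, bisected by $(\theta_1+\theta_2)/2$.
On this sector, for all $M$,
\[
\Bigl|z(h)-\sum_{k<M}E_{2k}h^k\Bigr|\le C^{M+1}M!\,|h|^M .
\]
To see this, note that $e^{-c/|h|}\le M!(|h|/c)^M$, and bound the terms with
$k$ between $M$ and $K/2$ by $C^{k+1}k!|h|^k$. If $2M\le K$ these bounds
decrease geometrically, $\delta$ being small. If $2M>K$ then
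$M|h|\ge\delta/2$, and each of them is at most $C(C'M|h|)^M$.

By Watson's theorem on Borel summation \cite{Ba}, such an estimate on a
sector of opening greater than $\pi$ implies that
$\Phi(\tau)=\sum E_{2k}\tau^k/k!$ grows at most exponentially along the
bisecting ray. This therefore holds for a dense set of rays. By (\ref{sub}),
$\Phi$ is entire of order at most $1/(1-\kappa)$. We now argue as in Ramis's
Tauberian theorem (see \cite{Ba}). Choose finitely many of these rays, with
gaps less than $(1-\kappa)\pi$. The Phragm\'en--Lindel\"of principle shows
that $\Phi$ is of exponential type, so $E$ converges.

Finally, (\ref{close}), Lemma \ref{quasi} and (W) give $z(h)=E(g)$. Thus
$(e^\xi,\lambda_E(\xi))\in\Sigma_{j,j'}$ for an open set of $\xi$, and by
analytic continuation for all $\xi$ in a right half-plane.
\end{proof}

The following lemma replaces both (\ref{bound}) and the positivity of
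$L(0)$. Its proof uses Hille's Green transform \cite{Hi}.

\begin{lemma}\label{green}
Let $j'-j\not\equiv0,\pm1\pmod N$, and let
$Z=\bigcap_{k\in\Z}\Sigma_{j+2k,j'+2k}$. There is a constant $C$ such that
$|\lambda|<C|a|^d$ on $Z$. In particular $Z$ has no point with $a=0$.
\end{lemma}

\begin{proof}
Exchanging $j$ and $j'$ if necessary, we have $j'=j+l$ with $2\le l\le N/2$.
Let $\mu=\gcd(4,N)$. Then $2l>\mu$ unless $l=2$ and $4\mid N$. In that case
$N\ge8$ and all the $Y_{j+2k}$ are proportional on $Z$, so we may replace
$l$ by $4$. Thus we may assume that $2l>\mu$, so that
\[
c_0=\tfrac12\bigl(\cos(\pi\mu/N)-\cos(2\pi l/N)\bigr)>0.
\]

Let $(a,\lambda)\in Z$ and write $-\lambda=|\lambda|e^{2i\alpha}$, with
$\alpha$ arbitrary if $\lambda=0$. Put $\phi=2\pi(j+2k)/N$ and
$\phi'=\phi+2\pi l/N$. Then
\[
2\cos(\alpha+\phi)\cos(\alpha+\phi')=\cos(2\alpha+\phi+\phi')+\cos(2\pi l/N).
\]
As $k$ varies, $2\alpha+\phi+\phi'$ runs modulo $2\pi$ through a progression
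of step $2\pi\mu/N$. Choose $k$ so that it is within $\pi\mu/N$ of $\pi$.
The right side is then at most $-2c_0$. So $\cos(\alpha+\phi)$ and
$\cos(\alpha+\phi')$ have opposite signs, and each has modulus at least
$c_0$.

There is a solution $v\not\equiv0$ of (\ref{ode}) which decays on both of
the rays $\arg y=\phi$ and $\arg y=\phi'$. Since $e^{iN\phi}=1$, the
function $f(r)=v(re^{i\phi})$ satisfies
$f''=(r^d+e^{2i\phi}(q_a-\lambda))f$. Multiplying by $\bar f$ and
integrating by parts, we get
\begin{multline*}
-\re\bigl(e^{-i\alpha}v'(0)\overline{v(0)}\bigr)
=\cos(\alpha+\phi)\int_0^\infty\bigl(|f'|^2+(r^d+|\lambda|)|f|^2\bigr)dr\\
+\re\int_0^\infty e^{i(\phi-\alpha)}q_a(re^{i\phi})|f|^2\,dr .
\end{multline*}
By Young's inequality $|q_a(y)|\le\frac{c_0}2(|y|^d+C|a|^d)$ for a suitable
$C$. Suppose that $|\lambda|\ge C|a|^d$. Then the left side is non-zero and
has the sign of $\cos(\alpha+\phi)$. The same computation on the other ray
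shows that it has the sign of $\cos(\alpha+\phi')$, a contradiction.
\end{proof}

To prove Theorem \ref{Three}, suppose that (\ref{sub}) holds with
$\kappa<1$. We may take $\kappa\geq0$. By Lemma \ref{sum}, $E$ converges and
the curve $\xi\mapsto(e^\xi,\lambda_E(\xi))$ lies in $\Sigma_{j,j'}$. Since
$\check E=E$, the identity (\ref{turn}) shows that this curve is invariant
under $(a,\lambda)\mapsto(\omega a,\omega^{-2}\lambda)$. By (\ref{rot}) it
lies in the analytic set $Z$ of Lemma \ref{green}. This set satisfies
(\ref{bound}) and has non-isolated points, so by Lemma \ref{alg} it contains
a point with $a=0$. That contradicts Lemma \ref{green}. \qed

\end{document}
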